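\documentclass{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,fullpage,hyperref}

\newtheorem{prop}{Proposition}[subsection]
\newtheorem{thm}[prop]{Theorem}
\newtheorem{lem}[prop]{Lemma}
\newtheorem{coro}[prop]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[prop]{Definition}
\newtheorem{ntn}[prop]{Notation}
\newtheorem{rem}[prop]{Remark}
\numberwithin{equation}{prop}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\renewcommand{\P}{\mathbb{P}}
\renewcommand{\O}{\mathcal{O}}
\newcommand{\HH}{\mathbf{H}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\En}{E^{\natural}}
\DeclareMathOperator{\supp}{Supp}
\DeclareMathOperator{\sym}{Sym}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\Alb}{Alb}

\begin{document}

\title{Betti numbers in \'etale towers in characteristic $p$}
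\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We estimate the growth of $p$-adic cohomology in an arbitrary Galois tower of \'etale covers of a smooth projective variety of characteristic $p$. We prove the Witt vector analogue of the $L^2$-vanishing which underlies Koll\'ar's conjecture on generically large fundamental groups. We also prove the analogue of Gromov's fibration theorem: the normalized first Betti number always converges, and its limit is nonzero exactly when the tower virtually comes from a curve of genus at least two.
\end{abstract}

\tableofcontents

\section*{Introduction}

Let $k$ be an algebraically closed field of characteristic $p>0$ and $X$ a smooth projective $k$-variety of dimension $n$. Let $X=X_0\leftarrow X_1\leftarrow\cdots$ be a tower of connected finite \'etale Galois covers of $X$ whose degrees $d_m$ tend to infinity. For products of covers of curves, Betti numbers were estimated by Beilinson, Bernstein and Deligne \cite[4.5.1]{BBD} in $\ell$-adic cohomology and by Caro \cite{Caro} in $p$-adic cohomology. When the degree grows on every factor, only the middle cohomology can grow like $d_m$. This paper treats an arbitrary $X$ and an arbitrary tower.

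Over $\C$ the question belongs to $L^2$-cohomology, since $b_i(X_m)/d_m$ converges to an $L^2$-Betti number \cite{Lueck}. Gromov \cite{Gromov} showed that if the first $L^2$-Betti number of the universal cover is nonzero, then the fundamental group is commensurable to that of a curve. Koll\'ar \cite[18.12.1]{Kollar} conjectured that $\chi(X,\omega_X)\geq 0$ when the fundamental group is generically large. Deng and Wang \cite{DW} proved this for linear groups, by showing that there are no $L^2$ holomorphic forms of degree less than $n$. For towers coming from the Albanese variety, Di Cerbo and Lombardi \cite{DCL} bounded the growth in terms of the defect of semismallness. In characteristic $p$ there is no discrete fundamental group and no harmonic theory. Apart from products of curves and liftable situations, the results we know of concern abelian covers, through generic vanishing \cite{Weissauer,Baudin}, or analytic Galois groups, to which the method of \cite{BLLS} applies.

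Say that a subvariety of $X$ is \emph{bounded} if the irreducible components of its preimages in the $X_m$ have bounded degree over it. From the bounded subvarieties we define in \ref{dfn-bounded} the \emph{defect} $\delta$ and the \emph{Shafarevich dimension} $\gamma$ of the tower. We have $\delta=0$ if only points are bounded, and $\gamma=n$ if the tower is generically large. Our results (\ref{main} and \ref{gromov}) are the following.
\begin{enumerate}
\item If $|i-n|>\delta$, then $b_i(X_m)=o(d_m)$.
\item If $i<\gamma$, then $\dim H^i(X_m,W\O)_\Q=o(d_m)$.
\item The sequence $b_1(X_m)/d_m$ converges to a rational number. The limit is nonzero if and only if, from some level on, the tower is pulled back from a curve of genus at least $2$.
\end{enumerate}
No hypothesis is made on liftability, on $p$, or on the Galois groups. We deduce L\"uck's approximation theorem for surfaces of characteristic $p$, a restriction on \'etale fundamental groups, sign theorems for Euler characteristics, and a Drinfeld--Vl\u{a}du\c{t} bound in every odd dimension.

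The proof takes place on the square of $X_m$. The primitive cohomology of degree $n-1$ has a canonical tensor, whose square and whose restriction to the diagonal both compute its dimension. We apply an index inequality to this tensor, on a divisor of high multiplicity along the diagonal.

Two difficulties have to be overcome. First, the Hodge--Riemann relations are not available in characteristic $p$. In the first chapter we derive the inequality that we need from the hard Lefschetz theorem. The idea of applying that theorem to projective bundles goes back to Bloch and Gieseker \cite{BG}. Second, our divisors have base points, near which their singularities are uncontrolled. In the second chapter we separate the diagonal from these base points by a blow-up of bounded size. This uses Siegel's lemma, and differentiation in the parameter direction as in Ein--K\"uchle--Lazarsfeld \cite{EKL}. The third chapter passes to towers. The growth of Seshadri constants in covers, which plays a part there, was proved over $\C$ in \cite{DCDC}.

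Unlike \cite{BBD} and \cite{Caro}, we only treat constant coefficients and we give no rate of decay. We do not prove that $b_i(X_m)/d_m$ converges in every degree for every tower.

\subsection*{Convention, notation of the paper}

Varieties are integral. We fix a prime $\ell\neq p$, write $H^*$ for cohomology with coefficients in $\Q_\ell$, and omit Tate twists. For $Y$ smooth and projective, $b_i(Y)$ is the dimension of its rigid, or rational crystalline, cohomology. It equals $\dim H^i(Y)$ by \cite{KM} and specialization. The space $H^i(Y,W\O)_\Q$ is the part of slope $<1$ of rational crystalline cohomology \cite[II.3.5]{Illusie}.

A $\Q$-Cartier divisor, its class and their pull-backs are denoted by the same letter. On a product, $L_1$ and $L_2$ are the pull-backs of $L$ from the two factors. Projective bundles parametrize quotients of rank one. Given an ample class $L$ on $Y$, we write $P^j(Y)\subset H^j(Y)$ for the primitive part.

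\section{An index inequality}

In this chapter $k=\overline{\F}_p$.

\subsection{Preliminaries on pure cohomology}

For a projective scheme $V$, the space $H^i(V)$ has weights $\leq i$. Let $\HH^i(V)$ be its quotient of weight $i$. Then $\HH^*(V)$ is a graded ring, contravariant in $V$. It satisfies the K\"unneth and projective bundle formulas, and it equals $H^*(V)$ when $V$ is smooth.

\begin{lem}\label{pure}
Let $V$ be a projective scheme. In 2, 3 and 4, suppose that $V$ is a variety of dimension $d$.
\begin{enumerate}
\item If $V'\to V$ is projective and surjective, then $\HH^*(V)\to\HH^*(V')$ is injective.
\item If $h$ is ample, then $h^j\colon \HH^{d-j}(V)\to\HH^{d+j}(V)$ is injective.
\item Let $V'$ be a general member of a very ample system $|h|$. If $x\in\HH^{d+1}(V)$ and $hx=0$, then $x|_{V'}=0$.
\item Let $E$ be an effective $\Q$-Cartier divisor. If $x\in\HH^*(V)$ vanishes in $\HH^*(\supp E)$, then $xE=0$.
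\end{enumerate}
\end{lem}

\begin{proof}
1) By cohomological descent, the kernel of $H^i(V)\to H^i(V')$ is filtered by subquotients of cohomology groups of degree $<i$ of proper schemes. It therefore has weights $<i$.

2) By \cite[Theorem 2.1]{BE}, $\HH^*(V)$ is a submodule of the intersection cohomology $IH^*(V)$. The latter satisfies the hard Lefschetz theorem \cite[5.4.10]{BBD}.

3) The universal hyperplane section is smooth over $V$. By generic base change, the intersection complex of $V$ thus restricts to that of $V'$, up to shift. Multiplication by $h$ is the restriction to $V'$ followed by the Gysin map $IH^{d+1}(V')\to IH^{d+3}(V)$. This Gysin map is injective, because $V\setminus V'$ is affine and so $IH^{d+2}(V\setminus V')=0$ \cite[4.1.1]{BBD}.

4) By 1 and \cite{deJong} we can suppose $V$ smooth. Then $xE$ is a combination of Gysin images of the restrictions of $x$ to smooth alterations of the components of $E$.
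\end{proof}

\begin{dfn}
A class of $\HH^{2i}(V)$ is \emph{algebraic} if it is a $\Q$-linear combination of classes $\ch_i$ of vector bundles. By means of Adams operations, such a class is the total Chern character of an element of $K^0(V)_\Q$. Algebraic classes are stable under products and pull-backs. On a smooth variety they are the rational cycle classes.
\end{dfn}

\subsection{A consequence of the hard Lefschetz theorem}

\begin{dfn}
We say that $f\in\overline{\Q}_\ell[t]$ is a \emph{volume polynomial} if there are a projective variety $V$, ample $\Q$-divisors $h_0,h_1$, an integer $J\geq0$ and classes $v,v'\in\HH^*(V)\otimes\overline{\Q}_\ell$, with $v\neq0$ of degree $\dim V-J$, such that
$$h_t^Jv=f(t)v',\qquad h_t^{J+1}v=0$$
identically in $t$, where $h_t=(1-t)h_0+th_1$.
\end{dfn}

\begin{lem}\label{volume}
\begin{enumerate}
\item Volume polynomials are stable under products and under multiplication by nonzero scalars.
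\item A polynomial of $\Q[t]$ which is positive on $[0,1]$ is a volume polynomial if it has degree $\leq1$, or if it has degree $2$ and two distinct real roots.
\item Every volume polynomial satisfies $\int_0^1f(t)\,dt\neq0$.
\end{enumerate}
\end{lem}

\begin{proof}
1) Take products of varieties, and rescale $v'$.

2) We take $v=1$. In degree $\leq 1$, use $\P^1$. A polynomial of the second kind is proportional to $(1+xt)^2-yt^2$ with $x,y\in\Q$ and $y>0$. It is therefore proportional to the determinant of
$$\begin{pmatrix}1+xt&yt\\ yt&y(1+xt)\end{pmatrix},$$
and this matrix is positive definite for $t\in[0,1]$. On the square of an elliptic curve, a positive definite rational symmetric matrix defines an ample class whose square is twice the determinant.

3) After scaling, $h_0$ and $h_1$ are line bundles. The tautological class $\eta$ of $\P(h_0\oplus h_1)$ is ample and satisfies $(\eta-h_0)(\eta-h_1)=0$. All monomials of degree $J+1$ in $h_0,h_1$ kill $v$. Hence
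$$\eta^{J+1}v=\eta\sum_{i=0}^Jh_0^ih_1^{J-i}v=(J+1)\Bigl(\int_0^1f(t)\,dt\Bigr)\eta v'.$$
The left side is nonzero by \ref{pure}.2.
\end{proof}

\begin{lem}\label{oscillation}
Let $K\subset\overline{\Q}_\ell$ be an imaginary quadratic field. Let $\varphi\in K[t]$ satisfy $\varphi(0)=1$ and $\varphi'(0)\notin\Q$. Then $\varphi(xt)$ cannot be a volume polynomial for all sufficiently small $x\in\Q$.
\end{lem}

\begin{proof}
Suppose it is, and embed $K$ in $\C$. Let $\mathcal{C}$ be the open set of real polynomials of degree $2$ which are positive on $[0,1]$ and have two distinct real roots. For $\kappa\in\C$, consider the real linear map $\Lambda_\kappa(Q)=\int_0^1Q(t)e^{\kappa t}dt$ on real polynomials of degree $\leq2$.

At $\kappa=2\pi i$ it sends $1$, $t$, $t(1-t)$ to $0$, $1/(2\pi i)$, $-1/(2\pi^2)$, so it is onto $\C$. Take $Q_0=1+\epsilon t(1-t)\in\mathcal{C}$ with $\epsilon>0$ small. By Hurwitz's theorem there is $\kappa$ close to $2\pi i$ with $\Lambda_\kappa(Q_0)=0$, and $\Lambda_\kappa$ is still onto.

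Write $\kappa=x\varphi'(0)+y$ with $x,y$ real, and choose rational sequences $x_m\to x$ and $y_m\to y$. For $m$ large,
$$f_m(t)=\varphi(x_mt/m)^m\,(1+y_mt/m)^m$$
is a volume polynomial, and $f_m$ tends to $e^{\kappa t}$ uniformly on $[0,1]$. The kernel of $Q\mapsto\int_0^1Qf_m$ therefore meets $\mathcal{C}$ for $m$ large. This kernel is defined over $\Q$ because $f_m\in K[t]$. So it contains some $Q\in\mathcal{C}\cap\Q[t]$. Then $Qf_m$ is a volume polynomial of integral zero, contrary to \ref{volume}.3.
\end{proof}

\begin{prop}\label{sign}
Let $V$ be a projective variety of dimension $d$ with an ample class $h$. Let $w\in\HH^{2i}(V)$ with $2i\leq d$, and put $z=h^{d-2i}w$. Suppose that $z$ is algebraic, that $hz=0$ and that $\int zw\in\Q$. Then $(-1)^i\int zw\geq0$.
\end{prop}

\begin{proof}
If $i=0$ then $w\in\Q$ and the assertion is clear. Suppose that $i>0$ and $(-1)^i\int zw<0$.

1) Let $V'=(\P^1\times\P^1)^i$, with rulings $f_j,f'_j$. Put $h'=\sum(f_j+f'_j)$ and $z'=\prod(f_j-f'_j)$. Then $h'z'=0$ and $\int z'^2=(-2)^i$. On $V\times V'$ put
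$$g=h+h',\qquad y=z\otimes z',\qquad v_1=w\otimes1,\qquad v_2=1\otimes z'.$$
The class $y$ is algebraic of degree $2d$, and $gy=0$. The classes
$$g^dv_1=\binom d{2i}z\otimes h'^{2i},\qquad g^dv_2=h^d\otimes z'$$
are killed by $g$. Hence $yv_1=\alpha g^dv_2$ and $yv_2=\beta g^dv_1$, where $\alpha$ and $\beta$ are rational and have the signs of $\int zw$ and $\int z'^2$. Thus $\alpha\beta<0$. Choose $\theta\in\overline{\Q}_\ell$ with $\theta^2=\alpha\beta$ and put $v=\theta v_1+\alpha v_2\neq0$. We get
$$yv=\theta g^dv,\qquad g^{d+1}v=0.$$

2) Write $Ny=\ch(\mathcal{E}_1)-\ch(\mathcal{E}_2)$ with $N>0$ and $\mathcal{E}_1,\mathcal{E}_2$ vector bundles. Choose a surjection $\O(-mg)^{\oplus e}\to\mathcal{E}_2$, with kernel $\mathcal{E}_3$. Since $gy=0$, the bundle $\mathcal{E}=(\mathcal{E}_1\oplus\mathcal{E}_3)(mg)$ has Chern character $e+Ny$. Its Segre classes of index $1,\dots,d-1$ vanish, and the one of index $d$ is $N'y$ with $N'\in\Q^\times$.

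Let $\xi$ be the tautological class of $\P(\mathcal{E})$ and put $J=d+e-1$. Then $v$ has degree $\dim\P(\mathcal{E})-J$. The module generated by $v$ under $g$, $y$ and $\xi$ is spanned by the $\xi^ag^bv$ with $a<e$ and $b\leq d$. It follows that $(\xi+ug)^{J+1}v=0$ and
$$(\xi+ug)^Jv=\Bigl(\binom Jd u^d+N'\theta\Bigr)\,\xi^{e-1}g^dv.$$
Denote the scalar by $\psi(u)$, and fix a rational $u_0>0$ such that $\xi+u_0g$ is ample. The polynomial $\varphi(t)=\psi(u_0+t)/\psi(u_0)$ contradicts Lemma \ref{oscillation}.
\end{proof}

\subsection{The result}

The inverse of the Lefschetz operator is not known to be algebraic. Cramer's rule will show that it becomes so after tensoring with a determinant.

\begin{dfn}
A \emph{frame} is a triple $(S,h,w)$ which satisfies the hypotheses of \ref{sign}, with $S$ smooth and $\int zw\neq0$. We write $w^+$ for the algebraic class $z$. A class $x\in\HH^*(V)$ is \emph{quasi-algebraic} if $x\otimes w^+$ is algebraic on $V\times S$ for some frame.

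A product of frames is a frame. Hence the quasi-algebraic classes form a $\Q$-algebra which contains the algebraic classes and is stable under pull-backs.
\end{dfn}

Let $Y$ be a smooth projective variety of dimension $n$ with an ample class $L$, and let $A\subset P^j(Y)$ be nondegenerate for the form $\int\alpha\alpha'L^{n-j}$. We put $c_A=\sum\alpha_a\otimes\alpha_a^*\in H^{2j}(Y\times Y)$, where $(\alpha_a)$ and $(\alpha^*_a)$ are bases of $A$ with $\int\alpha_a\alpha^*_{a'}L^{n-j}=\delta_{aa'}$. We write $c_j$ when $A=P^j(Y)$.

\begin{lem}\label{cramer}
The classes $c_j$, for $j\leq n$, are quasi-algebraic.
\end{lem}

\begin{proof}
We use induction on $j$. The K\"unneth component of the diagonal in $H^j\otimes H^{2n-j}$ is algebraic \cite{KM}. Up to sign it equals $\sum_{i\geq0}L_1^iL_2^{n-j+i}c_{j-2i}$. So $\iota=L_2^{n-j}c_j$ is quasi-algebraic. The same is then true of $\iota'=L_1^{n-j}c_j$ and of $\tau=L_1^{n-j}L_2^{n-j}c_j$.

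Let $b=\dim P^j(Y)$, which we can suppose positive. Let $S=Y^b\times Y^b$, and let $h$ be the sum of the pull-backs of $L$. Let $\mathrm{Alt}$ be the antisymmetrization of tensors in each of the two groups of $b$ factors. It is induced by a signed sum of automorphisms of $S$. Placing the two factors of each tensor in different groups, put
$$w=\mathrm{Alt}(c_j^{\otimes b}),\qquad z=h^{2b(n-j)}w.$$
All the factors of $w$ are primitive. So $hz=0$, and $z$ is a nonzero rational multiple of $\mathrm{Alt}(\tau^{\otimes b})$. In particular $z$ is quasi-algebraic. Moreover $\int zw\in\Q^\times$, because the matrix of $c_j$ is, up to sign, the inverse of the Gram matrix of $P^j(Y)$.

In $\iota\otimes\iota'\otimes\tau^{\otimes(b-1)}$, leave the two factors of degree $j$ aside and apply $\mathrm{Alt}$ to the other $2b$. By the cofactor expansion of the determinant, the result is a nonzero rational multiple of $c_j\otimes z$. So $c_j\otimes z$ is quasi-algebraic.

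Choose a frame $(S',h',w')$ such that $z\otimes w'^+$ and $c_j\otimes z\otimes w'^+$ are algebraic. Then $(S\times S',h+h',w\otimes w')$ is a frame, and it shows that $c_j$ is quasi-algebraic.
\end{proof}

\begin{thm}\label{index}
Let $V$ be a projective variety of dimension $2r$ with an ample class $\omega$. Let $\phi\in\HH^{2r}(V)$ be quasi-algebraic, with $\omega\phi=0$ and $\int\phi^2\in\Q$. Then $(-1)^r\int\phi^2\geq0$.
\end{thm}

\begin{proof}
Take a frame $(S,h,w)$, with $w$ of degree $2i$, such that $\phi\otimes w^+$ is algebraic. Proposition \ref{sign} gives $(-1)^i\int w^+w>0$. It also applies to the class $\phi\otimes w$ on $(V\times S,\omega+h)$, and gives $(-1)^{r+i}\int\phi^2\int w^+w\geq0$.
\end{proof}

\section{An estimate on a fixed variety}

In this chapter $k=\overline{\F}_p$. Let $Y$ be a smooth projective variety of dimension $n=r+1\geq2$, and let $L$ be a very ample line bundle such that $T_Y\otimes L$ is globally generated. Let $I$ be the ideal of the diagonal $\Delta\subset Y\times Y$.

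We are given an integer $T\geq8$ and an ideal $\fq\subset I^T$ generated by sections of $L\boxtimes L$. We suppose that its zero locus $B$ is finite over a dense open subset of the first factor.

\subsection{Auxiliary sections}

\begin{ntn}\label{ntn-par}
Fix an integer $C_1$ with $(1+5/C_1)^{-n}>1-4^{-n}/2$, and put $b=2\cdot4^n(C_1+5)$. These constants depend only on $n$. Let $u$ be a large multiple of $16$, and put
$$s=uT/8,\qquad t=s/2,\qquad a=C_1s,\qquad \mathcal{R}=H^0(Y\times Y,L^a\boxtimes L^u).$$
Let $\nu(s)=\binom{s+n-1}{n}$ be the number of monomials of degree $<s$ in $n$ variables. We have $u\leq s$ and $\nu(4s)\leq4^n\nu(s)$.

Let $\fa$ be the ideal generated by $\fq^u$ and by the divided derivatives of order $<s$, \emph{in the first variable}, of the sections $f\in\mathcal{R}$ which lie in $I^{2s}$. Then $\fa\subset I^s$, and the zero locus of $\fa$ is contained in $B$.
\end{ntn}

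\begin{lem}\label{nef}
Let $V\to Y\times Y$ be a morphism from a projective variety such that $\fa\O_V=\O(-F_0)$ is invertible. Then $(a+s)L_1+uL_2-F_0$ is nef.
\end{lem}

\begin{proof}
The derivatives of $f$ are the coordinates of a section of $\mathcal{P}\boxtimes L^u$, where $\mathcal{P}$ is the bundle of principal parts of order $s-1$ of $L^a$. The graded pieces of $\mathcal{P}$ are the $\sym^j\Omega_Y\otimes L^a$ with $j<s$. By hypothesis $\Omega_Y$ is a subbundle of a sum of copies of $L$. So $\sym^j\Omega_Y$ is a subbundle of a sum of copies of $L^j$. Therefore $\mathcal{P}^\vee\otimes L^{a+s}$ is an iterated extension of globally generated bundles, and it is nef. The line bundle of the statement is a quotient of a sum of pull-backs of this bundle and of $L^{a+s-u}$.
\end{proof}

The next proposition says that $\fa$ is comparable to a power of $I$ on a neighbourhood of $\Delta$ which is pinched along a divisor $D$. What matters is that the class of $D$ does not depend on $T$.

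\begin{prop}\label{zero}
For $u$ large there is an effective $\Q$-divisor $D\sim_\Q bL$ on the second factor with the following property. Let $R$ be a discrete valuation ring with valuation $w$, and let $\mathrm{Spec}\,R\to Y\times Y$ be a morphism such that $w(D)<w(I)<\infty$. Then $w(\fa)<4s\,w(I)$.
\end{prop}

\begin{proof}
1) Let $y\in Y$ be a point over which $B$ is finite. The generators of $\fq$ give sections of $L$ which vanish to order $T$ at $y$ and have finitely many common zeros. On the blow-up of $y$, the class $L-TE_y$ is thus nef, and $L-(T/2)E_y$ is ample. By Serre vanishing, for $u$ large, $L^u$ separates the jets of order $<uT/2=4s$ at $y$.

Choose $\nu(4s)$ sections of $L^u$ whose jets at $y$ are independent. Multiplying them by sections of $L^a$ on the first factor, we see that the image of $\mathcal{R}$ modulo $I^{4s}$ has dimension at least $\nu(4s)h^0(L^a)$.

2) For $j<4s$, let $Q_j\subset H^0(Y,\sym^j\Omega_Y\otimes L^{a+u})$ be the space of leading terms of the elements of $\mathcal{R}$ lying in $I^j$. Let $n_j$ be the rank of the subsheaf which it generates. Embed $\sym^j\Omega_Y$ in a sum of copies of $L^j$. We can choose $n_j$ elements of $Q_j$ and $n_j$ coordinates with a nonzero determinant
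$$\sigma_j\in H^0(Y,L^{n_j(a+u+j)}).$$
These coordinates are injective on $Q_j$, so $\dim Q_j\leq n_jh^0(L^{a+5s})$. By 1) and the choice of $C_1$, for $u$ large we get
$$\sum_{j<4s}n_j\geq\nu(4s)\frac{h^0(L^a)}{h^0(L^{a+5s})}\geq\nu(4s)-\frac{\nu(s)}2.$$
Let $\mathcal{N}$ be the set of multi-indices $\mu$ with $2s\leq|\mu|<4s$. It follows that
\begin{equation}\label{corank}
n':=\sum_{2s\leq j<4s}n_j\geq|\mathcal{N}|-\nu(s)/2.
\end{equation}
The product $\sigma=\prod_{2s\leq j<4s}\sigma_j$ is a section of a power of $L$ of exponent at most $4^n\nu(s)(C_1+5)s$. We can therefore choose $D\sim_\Q bL$ with
$$D\geq\frac2{s\nu(s)}\,\mathrm{div}(\sigma).$$

3) Put $d=w(I)>0$ and suppose $w(\fa)\geq4sd$. We must show that $w(D)\geq d$. We can suppose $R$ complete. Choose \'etale coordinates on $Y$ and a trivialization of $L$ near the centre of $w$. Let $v=(v_1,\dots,v_n)$ be the differences of the coordinates of the two factors. A section $f\in\mathcal{R}$ lying in $I^{2s}$ has an expansion $\sum_{|\mu|\geq2s}f_\mu v^\mu$, where the $f_\mu$ are functions on the second factor. Derivatives in the first variable are derivatives in $v$.

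At our $R$-point we have $f_\mu\in R$ and $v=\varpi v^0$, where $w(\varpi)=d$ and $v^0\in R^n$. After renumbering we can take $v^0_1=1$. With indeterminates $V=(V_1,\dots,V_n)$, consider
$$\Phi\colon R^{\mathcal{N}}\to R[V]/(V-v^0)^s,\qquad (g_\mu)\mapsto\sum g_\mu\varpi^{|\mu|}V^\mu.$$
The Taylor coefficients of order $<s$ at $v^0$ of the series $\sum f_\mu\varpi^{|\mu|}V^\mu$ lie in $\fa R$. Its terms with $|\mu|\geq4s$ are divisible by $\varpi^{4s}$. So $\Phi((f_\mu)_{\mu\in\mathcal{N}})$ is divisible by $\varpi^{4s}$.

On the other hand, the monomials $V_1^{2s}V^\mu$ with $|\mu|<s$ form a basis of the target. So the image $M$ of $\Phi$ contains $\varpi^{3s}$ times the target. Hence $M$ is free of rank $\nu(s)$ and $\Phi((f_\mu))\in\varpi^sM$. The surjection $R^{\mathcal{N}}\to M$ splits. We get a basis of $R^{\mathcal{N}}$ in which $\nu(s)$ fixed coordinates of every vector $(f_\mu)$ are divisible by $\varpi^s$.

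Take the $n'$ vectors given by sections whose leading terms were chosen in 2). By \eqref{corank}, each maximal minor of their matrix in this basis involves at least $\nu(s)/2$ of those coordinates. The ideal of maximal minors does not depend on the basis. It contains $\sigma$, which is the determinant of a block triangular matrix obtained by applying $n'$ linear forms to our vectors. Thus $w(\sigma)\geq sd\,\nu(s)/2$, which gives $w(D)\geq d$.
\end{proof}

\subsection{Ample classes near the diagonal}

\begin{ntn}\label{ntn-W}
Let $Z\in|L|$ be a general member. It is smooth, connected and of dimension $r$, and it is not contained in $\supp D$. Put $W=Z\times Y$ and $\Gamma=\Delta\cap W\simeq Z$. The set $B\cap W$ is contained in the union of a closed set of dimension $r$ and of $S\times Y$, for some closed $S\subsetneq Z$. If $\dim B\leq n$ we can take $S=\emptyset$.

Let $W_1$ be the blow-up of $W$ along $\Gamma$. Its exceptional divisor is $E=\P(\Omega_Y|_Z)$, with tautological class $\eta=-E|_E$. On $E$ we have $L_1=L_2=:L$. For a rational number $\rho\geq2C_1+4$, we define on $E$ the classes
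$$e=\eta+8bL,\qquad\lambda=(\rho-8b)L,\qquad\zeta=e+\lambda=\eta+\rho L.$$
\end{ntn}

\begin{prop}\label{model}
There exist birational morphisms of projective varieties $W_3\to W_2\to W_1$, effective $\Q$-Cartier divisors $\En,M,M'$ on $W_2$ and $F$ on $W_3$, and rational numbers $\rho',\rho''$, with the following properties.
\begin{enumerate}
\item We have $E=\En+M$. The divisors $M$ and $M'$ lie over $E\cap\supp D$, and $F$ lies over $B\cap W$.
\item The class $\omega=\rho'L_1+2L_2-E-M'$ is ample on $W_2$. The class $\xi=\rho''L_1+uL_2-F+\omega$ is ample on $W_3$.
\item Over $\supp\En$, the classes $\En$, $\omega$ and $\xi$ restrict to the pull-backs of $-e$, $\zeta$ and $(t+1)\zeta$.
\end{enumerate}
\end{prop}

\begin{proof}
1) Choose $N>0$ such that $ND$ is integral. Let $W_2$ be the normalized blow-up of $W_1$ along the product of the ideals $\O(-NE)+\O(-jND)$ for $j=1$ and $j=8$. Write the pull-backs of these ideals as $\O(-NM_j)$. Then $E-M_j$ and $jD-M_j$ are effective with disjoint supports, and $-M_1-M_8$ is ample over $W_1$. Put
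$$G=E-M_1,\qquad \En=E-M_8\leq G,\qquad M=M_8,\qquad M'=\epsilon(M_1+M_8).$$
Near $\supp G$ we have $E=D+G$. Near $\supp\En$ we have $M_1=D$ and $M_8=8D$. In particular $\En$ restricts to $-e$ on its support.

Since $L$ is very ample, $L_1+L_2-E$ is nef on $W_1$. It is also ample over $W$, so $(\rho-2)L_1+2L_2-E$ is ample on $W_1$. In particular $\zeta$ is ample on $E$. Take $\epsilon>0$ small and rational, and put $\rho'=\rho-2+9b\epsilon$. Then $\omega$ is ample, and it restricts to $\zeta$ on $\supp\En$.

2) Every discrete valuation of the function field centred at a point of $\supp G$ satisfies $w(E)>w(D)$. We use \ref{zero} and the valuative criterion for integral dependence \cite[\S6.8]{HS}. They show that $\O(-4sE)$ is integral over $\fa\O_{W_2}$ on an open neighbourhood $U$ of $\supp G$. We can suppose $E=D+G$ on $U$. On $U\setminus\supp G$ we then have $t(E+8D)=9tE\geq4sE$.

We can therefore define an ideal $\fc$ on $W_2$ by gluing
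\begin{itemize}
\item the integral closure of $\fa^N\O+\O(-Nt(E+8D))$ on $U$, and
\item the integral closure of $\fa^N\O$ on the complement of $\supp G$.
\end{itemize}
Let $W_3$ be the normalized blow-up of $\fc$, and write $\fc\O_{W_3}=\O(-NF)$. Then $F$ lies over $B\cap W$. Near $\supp\En$ we have $\fa\O\subset\O(-2tE)\subset\O(-t(E+8D))$, so that $F=t(E+8D)$ there.

3) Put $\rho''=t(\rho+8b)-u$ and $H=\rho''L_1+uL_2$. The class $H-t(E+8D)$ restricts to $t\zeta$ on $E$. This proves assertion 3.

We now show that $H-F$ is nef. We may pass to a normal model over $W_3$ on which $\fa\O=\O(-F_0)$ and $\fa^N\O+\O(-Nt(E+8D))$ are invertible. Since $\rho''\geq a+s$, the class $H-F_0$ is nef by \ref{nef}. The divisor $F_0-F$ is effective and lies over $\supp G$. So $H-F$ has nonnegative degree on every curve not contained in $\supp(F_0-F)$.

Over $U$, the divisor $F$ is locally equal either to $F_0$ or to $t(E+8D)$. Hence $F=t(E+8D)$ near $\supp(F_0-F)$. A curve contained in this support maps to $E\subset W_1$, and on it $H-F$ has the degree of $t\zeta$, which is nonnegative.

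Thus $H-F$ is nef. It is also ample over $W_2$. Adding the pull-back of the ample class $\omega$, we find that $\xi$ is ample.
\end{proof}

\subsection{The result}

By the \emph{Chern ratios} of $(Y,L)$ we mean the degrees of the monomials of weight $n$ in $L$ and the Chern classes of $Y$, divided by $(L^n)$. They do not change in a finite \'etale cover.

\begin{lem}\label{local}
We can choose $\rho>8b$, depending only on $n$ and the Chern ratios, with the following property. There is $y\in H^{2r-2}(E)$, a rational polynomial in $\eta$, $L$ and the Chern classes of $Y$, such that
$$\zeta^2y=\lambda^r\zeta,\qquad(-1)^{r-1}\int_Ey^2\zeta(\zeta+\lambda)\geq\frac12\int_Z\lambda^r.$$
\end{lem}

\begin{proof}
We have $H^*(E)=H^*(Z)[e]/(P)$ with $P(e)=e^{r+1}+p_1e^r+\dots+p_re$. Here $p_i\in H^{2i}(Z)$ is a polynomial in $bL$ and the Chern classes of $Y$. There is no constant term because $\dim Z=r$. As $\rho\to\infty$, the ratios
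\begin{equation}\label{ratios}
\int_Zp_{i_1}\cdots p_{i_j}\lambda^{r-i_1-\dots-i_j}\Big/\int_Z\lambda^r\qquad(j\geq1)
\end{equation}
tend to $0$, at a rate which depends only on $n$ and the Chern ratios. For $\rho$ large we can thus put $\mu=-\int_Z\lambda^r/\int_ZP'(-\lambda)\in\Q$.

The polynomial $\lambda^re+\mu P(e)$ vanishes at $e=-\lambda$ for degree reasons. Its derivative vanishes there by the choice of $\mu$. Let $y$ be its quotient by $(e+\lambda)^2$. Then $\zeta^2y=\lambda^re=\lambda^r\zeta$ in $H^*(E)$.

The number $(-1)^{r-1}\int_Ey^2\zeta(\zeta+\lambda)/\int_Z\lambda^r$ is a universal rational function of the ratios \eqref{ratios}, regular at the origin. It suffices to check that its value at the origin exceeds $1/2$. So take $P=e^{r+1}$ and $\int\lambda^re^r=1$. Then
$$y=\sum_{i=0}^{r-1}(-1)^i\frac{r-i}{r+1}\lambda^{r-1-i}e^i,\qquad
\zeta y=\lambda^r-\frac1{r+1}\sum_{i=0}^r(-1)^i\lambda^{r-i}e^i.$$
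This gives $\int y^2\zeta^2=(-1)^{r-1}/(r+1)$ and $\int y^2\zeta\lambda=(-1)^{r-1}r/(2r+2)$. The value is therefore $(r+2)/(2r+2)$.
\end{proof}

Suppose $Y$ defined over $\F_q$. Let $H^r_0(Y)\subset H^r(Y)$ be the sum of the generalized Frobenius eigenspaces for the eigenvalues $\alpha$ such that $\alpha/q$ is not an algebraic integer. It does not depend on the choice of $\F_q$.

\begin{thm}\label{fixed}
There is a constant $C$, depending only on $n$ and the Chern ratios of $(Y,L)$, such that:
\begin{enumerate}
\item if $\dim B\leq n$, then $\dim P^{n-1}(Y)\leq C\,(L^n)/T$;
\item in all cases, $\dim H^{n-1}_0(Y)\leq C\,(L^n)/T$.
\end{enumerate}
\end{thm}

\begin{proof}
0) Put $A=P^r(Y)$ in the first case and $A=H^r_0(Y)$ in the second. Put $c=c_A$ and $\beta=\dim A$. We check that $A$ is a nondegenerate subspace of $P^r(Y)$, that $c$ is quasi-algebraic, and that $A$ restricts to zero on the set $S$ of \ref{ntn-W}.

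In the first case this follows from \ref{cramer} and $S=\emptyset$. In the second case, the form $\int\alpha\alpha'L$ pairs each eigenvalue with its complex conjugate. So $A$ is orthogonal to the sum of the other eigenspaces, and this sum contains $LH^{r-2}(Y)$. Hence $A$ is nondegenerate and primitive. The projector onto $A$ is a rational polynomial in Frobenius. Applying it to one factor of $c_r$ shows that $c$ is quasi-algebraic. Finally, since $\dim S<r$, the eigenvalues on $H^r(S)$ are divisible by $q$ \cite[XXI, \S5]{SGA7}, so $A|_S=0$.

1) We restrict $c$ to $W$. We have $L^2A=0$, so $(LA)|_Z=0$ by \ref{pure}.3. Together with the definition of $c$, this gives
\begin{equation}\label{c-rel}
cL_1=0,\qquad cL_2^2=0,\qquad\int_Wc^2L_2=(-1)^r\beta,\qquad c|_\Gamma=\theta\lambda^r,\quad\text{where }\theta=\beta\Big/\int_Z\lambda^r.
\end{equation}
We take $\rho$ and $y$ from \ref{local} and compute in $\HH^*(W_3)$, using \ref{pure}.1 and \ref{pure}.4.

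The divisors $M$ and $M'$ lie over $\Gamma\cap\supp D$, which has dimension less than $r$. So $cM=cM'=0$. The classes $cL_2$ and $c^2$ have degree greater than $2r$ and vanish on $S\times Y$. So they vanish in $\HH^*(B\cap W)$, and they are killed by $E$, $M'$ and $F$. Hence
\begin{equation}\label{c-rel2}
c\,\omega=2cL_2-\theta\lambda^r\En,\qquad cL_2\xi=0,\qquad c^2\xi=(u+2)c^2L_2.
\end{equation}

2) Extend $y$, $\lambda$ and $\zeta$ to $W_1$ by replacing $\eta$ with $-E$ and pulling the other classes back from $Z$. Consider the quasi-algebraic class
$$\phi=c+\theta y\En\in\HH^{2r}(W_2).$$
By \eqref{c-rel2} and \ref{model}.3, we have $\phi\omega=2cL_2+\theta(\zeta y-\lambda^r)\En$. Therefore
$$\phi\,\omega\,\xi=(t+1)\theta(\zeta^2y-\lambda^r\zeta)\En=0.$$
The cycle $\En$ pushes forward to $E$ on $W_1$, because $M$ lies over a set of codimension $2$. So
\begin{align*}
\int_{W_3}\phi^2\xi&=(-1)^r(u+2)\beta+(t+1)\theta^2\int_E(2\lambda^r\zeta y-y^2\zeta e)\\
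&=(-1)^r(u+2)\beta+(t+1)\theta^2\int_Ey^2\zeta(\zeta+\lambda).
\end{align*}
This is a rational number.

3) Let $V_3$ be a general member of a very ample multiple of $\xi$, and let $V$ be its image in $W_2$. It is a variety of dimension $2r$, birational to $V_3$, on which $\omega$ is ample. By \ref{pure}.3 the class $\phi\omega$ vanishes on $V_3$. By \ref{pure}.1 it vanishes on $V$. Theorem \ref{index}, applied to $\phi|_V$, gives $(-1)^r\int\phi^2\xi\geq0$. With \ref{local} this yields
$$(u+2)\beta\geq\frac{t+1}2\cdot\frac{\beta^2}{\int_Z\lambda^r}.$$
Since $t=uT/16$ and $\int_Z\lambda^r=(\rho-8b)^r(L^n)$, we can take $C=64(\rho-8b)^r$.
\end{proof}

\section{Betti number estimates in towers}

We return to an arbitrary algebraically closed field $k$ of characteristic $p$, and to the tower $(X_m)$ of the introduction. Let $G_m$ be the Galois group of $X_m/X$.

\subsection{Bounded subvarieties}

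\begin{dfn}\label{dfn-bounded}
A closed subvariety $V\subset X$ is \emph{$N$-bounded} if, for every $m$, the irreducible components of its preimage in $X_m$ have degree at most $N$ over $V$. Equivalently, the fundamental group of the normalization of $V$ has image of order at most $N$ in $\varprojlim G_m$.

For a closed subvariety $W\subset X$, let $e(W)$ be the largest integer $e$ such that $W$ is covered by a family of bounded subvarieties of dimension $e$. By this we mean that there exist an integer $N$, a variety $S$ and a closed subvariety $R\subset S\times W$ dominating both factors, such that the components of the general closed fibres of $R\to S$ are $N$-bounded of dimension $e$. The \emph{defect} and the \emph{Shafarevich dimension} of the tower are
$$\delta=\max_W\,(\dim W+e(W))-n,\qquad\gamma=n-e(X).$$
\end{dfn}

We have $\delta\geq n-\gamma\geq0$, and $\gamma\geq1$ because $d_m\to\infty$. If a morphism $X\to X'$ contracts every bounded subvariety, then $\delta\leq\dim(X\times_{X'}X)-n$ and $\gamma$ is at least the dimension of the image. We do not assume that a morphism contracting exactly the bounded subvarieties exists.

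\begin{lem}\label{L}
There is a very ample line bundle $L$ on $X$ such that $T_X\otimes L$ is globally generated and such that, for every $m$, the pull-back of $L$ to $X_m$ is very ample and its sections take arbitrary values on any given fibre of $X_m\to X$.
\end{lem}

\begin{proof}
The argument is that of \cite{Keeler}. Let $H$ be very ample, let $\mathcal{A}$ be the direct image of $\O_{X_m}$, and let $\mathrm{Fr}$ be the absolute Frobenius of $X$. Since the cover is \'etale, $\mathrm{Fr}^*\mathcal{A}\simeq\mathcal{A}$. The trace map thus gives a surjection
$$\mathrm{Fr}^j_*(\omega_X\otimes\mathcal{A}\otimes H^{p^j(n+1)})\to\omega_X\otimes\mathcal{A}\otimes H^{n+1}.$$
For $j$ large the source is $0$-regular, by Serre vanishing. So the target is globally generated. We take $L=\omega_X\otimes H^{n+1+j'}$ with $j'\geq 1$ large and independent of $m$.
\end{proof}

\begin{prop}\label{siegel}
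For every $T$ there is a closed subset $\overline{B}\subset X\times X$ with the following properties.
\begin{enumerate}
\item For $m$ large, there is an ideal $\fq_m$ on $X_m\times X_m$, generated by sections of $L\boxtimes L$ vanishing to order $T$ along the diagonal, whose zero locus lies over $\overline{B}$.
\item We have $\dim\overline{B}\leq n+\delta$.
\item The components of $\overline{B}$ which dominate the first factor have dimension at most $2n-\gamma$.
\end{enumerate}
\end{prop}

\begin{proof}
1) Let $R_m$ be the space of sections of $L\boxtimes L$ on $X_m\times X_m$ which are invariant under the diagonal action of $G_m$. Let $R'_m\subset R_m$ be the subspace of those vanishing to order $T$ along the diagonal. The infinitesimal neighbourhoods of the diagonal of $X_m$ are $G_m$-torsors over those of the diagonal of $X$. So the codimension of $R'_m$ is at most
$$N=h^0(X\times X,(L\boxtimes L)\otimes\O/I^T),$$
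which does not depend on $m$. Let $\fq_m$ be generated by $R'_m$, and let $B_m$ be its zero locus. Since $R'_m$ pulls back into $R'_{m+1}$, the images of the $B_m$ in $X\times X$ decrease. They are eventually equal to a closed set $\overline{B}$, which is symmetric.

2) For a closed point $y\in X_m$, the restriction $R_m\to H^0(\{y\}\times X_m,L)$ is onto. Indeed, take a section $\sigma$ of $L$ which is nonzero at $y$ and zero at its other conjugates. For any section $\tau$, the sum $\sum_{g\in G_m}g(\sigma\boxtimes\tau)$ restricts to a nonzero multiple of $\tau$.

Hence the sections of $L$ vanishing on the fibre $(B_m)_y$ have codimension at most $N$. By \ref{L}, $(B_m)_y$ contains at most $N$ points of each fibre of $X_m\to X$.

Now let $V$ be a subvariety of a closed fibre of $\overline{B}$. For every $m$, some component of its preimage lies in some $(B_m)_y$. Thus $V$ is $N$-bounded. By symmetry this holds for both projections.

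3) Let $R$ be a component of $\overline{B}$, with images $W_1$ and $W_2$ in the two factors. By 2),
$$\dim R-\dim W_1\leq e(W_2),\qquad\dim R-\dim W_2\leq e(W_1).$$
Adding these gives $\dim R\leq n+\delta$. If $W_1=X$, the second inequality gives $\dim R\leq n+e(X)$.
\end{proof}

\subsection{The result and some applications}

\begin{thm}\label{main}
Let $X$ be a smooth projective $k$-variety of dimension $n$. Let $(X_m)$ be a tower of connected finite \'etale Galois covers of degrees $d_m\to\infty$, with defect $\delta$ and Shafarevich dimension $\gamma$.
\begin{enumerate}
\item If $|i-n|>\delta$, then $b_i(X_m)/d_m\to0$.
\item If $i<\gamma$, then $\dim H^i(X_m,W\O)_\Q/d_m\to0$.
\end{enumerate}
\end{thm}

\begin{proof}
By Poincar\'e duality we can suppose $i<n-\delta$ in the first case. The case $i=0$ is trivial, so let $i\geq1$. Fix $T\geq8$ and take $\overline{B}$ from \ref{siegel}.

1) Let $X'$ be the intersection of $c=n-i-1$ general members of $|L|$. It is smooth of dimension $i+1\geq2$, and its preimage $Y$ in $X_m$ is connected. We have
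$$T_{X'}=\Omega^i_{X'}\otimes\omega_X^{-1}\otimes L^{-c}.$$
The bundles $\Omega_{X'}\otimes L^2$ and $\omega_X^{-1}\otimes L^n$ are globally generated, so $T_{X'}\otimes L^{3n}$ is too. The Chern ratios of $(Y,L^{3n})$ depend neither on $m$ nor on $T$. The degree of $Y$ is a constant times $d_m$.

Two distinct points impose independent conditions on $|L|$. So, for each component $R$ of $\overline{B}$, the part of $R\cap(X'\times X')$ outside the diagonal has dimension at most $\dim R-2c$. In the first case $n+\delta-2c\leq i+1$, and therefore $\overline{B}\cap(X'\times X')$ has dimension at most $\dim X'$. In the second case $2n-\gamma-2c\leq i+1$, and the same bound holds over a dense open subset of the first factor.

2) Fix $m$ large. The variety $Y$, the line bundle $L^{3n}$ and the restriction of $\fq_m^{3n}$ satisfy the geometric hypotheses of \ref{fixed}.1 in the first case, and of \ref{fixed}.2 in the second. These data and $X_m$ are defined over a finitely generated $\F_p$-algebra. Specializing at a general closed point preserves the hypotheses, the Chern numbers and the Betti numbers. It also preserves the Newton polygon of $H^i_{\mathrm{crys}}(X_m)$ \cite{Crew}. For this $m$ we can therefore suppose $k=\overline{\F}_p$.

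By weak Lefschetz, $H^j(X_m)=H^j(Y)$ for $j\leq i$. In the first case we get
$$b_i(X_m)-b_{i-2}(X_m)=\dim P^i(Y)\leq C'd_m/T,$$
with $C'$ independent of $m$ and $T$. In the second case, Frobenius has the same characteristic polynomial on crystalline and on $\ell$-adic cohomology \cite{KM}. An eigenvalue of slope $<1$ is not divisible by $q$. So
$$\dim H^i(X_m,W\O)_\Q\leq\dim H^i_0(Y)\leq C'd_m/T.$$
We let $m$, and then $T$, tend to infinity. In the first case we conclude by induction on $i$.
\end{proof}

\begin{thm}\label{gromov}
The sequence $b_1(X_m)/d_m$ converges to a rational number. More precisely:
\begin{enumerate}
\item If $\gamma\geq2$, the limit is $0$.
\item If $\gamma=1$, there exist an integer $m_0$, a morphism $f\colon X_{m_0}\to C$ onto a smooth projective curve with $f_*\O=\O$, and \'etale covers $C_m\to C$, such that $X_m=X_{m_0}\times_CC_m$ for $m\geq m_0$. The limit is $(2g(C)-2)/d_{m_0}$.
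\end{enumerate}
In particular, the limit is nonzero if and only if the tower is eventually pulled back from an \'etale tower over a curve of genus at least $2$.
\end{thm}

\begin{proof}
The slopes of $H^1$ are symmetric about $1/2$, so $b_1\leq2\dim H^1(W\O)_\Q$. The first assertion thus follows from \ref{main}.2. The second is clear for $n=1$. Suppose $\gamma=1$ and $n\geq2$.

1) There are infinitely many $N$-bounded prime divisors of bounded degree on $X$. The components of their preimages in $X_m$ have degree at most some $N'$ independent of $m$. Fix $m_0$ with $d_{m_0}(L^n)>N'^2$.

On $X_{m_0}$, infinitely many of these components are numerically equivalent. If $D'$ and $D''$ are two distinct ones, the Hodge index theorem for divisors gives
$$0\leq D'D''L^{n-2}\leq\frac{N'^2}{d_{m_0}(L^n)}<1.$$
So they are disjoint. By \cite[Theorem 1.1]{BPS}, infinitely many pairwise disjoint prime divisors on a smooth projective variety are, with finitely many exceptions, supports of fibres of a morphism onto a smooth curve. Let $f\colon X_{m_0}\to C$ be this morphism, with $f_*\O=\O$.

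2) For $m\geq m_0$, let $X_m\to C_m\to C$ be the Stein factorization. The cover $C_m/C$ is Galois. Since the base is a curve, the general fibres of $X_m\to C_m$ are integral \cite[\S7]{Badescu}. Their degree over the fibres of $f$ is $[X_m:X_{m_0}]/[C_m:C]$. This integer does not decrease with $m$, and by 1) it is at most $N$. Increasing $m_0$, we can suppose that it is $1$.

Since $X_m/X_{m_0}$ is \'etale, the ramification index of $C_m$ over a point $x\in C$ divides the multiplicities of the components of $f^*(x)$. These indices are therefore bounded, and they equal $1$ outside a fixed finite set. They do not decrease with $m$. Increasing $m_0$ again, we can suppose that every $C_m/C$ is \'etale. Then $X_m\to X_{m_0}\times_CC_m$ is an \'etale cover of degree $1$, hence an isomorphism.

3) Let $V$ be an integral fibre of $f$. It is also a fibre of $X_m\to C_m$. The abelian subvariety of $\Alb(X_m)$ generated by $V$ has dimension bounded independently of $m$. The map from $X_m$ to the quotient contracts one fibre, hence all of them, so it factors through $C_m$. Thus
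$$b_1(X_m)=2\dim\Alb(X_m)=2g(C_m)+O(1),$$
and Hurwitz's formula gives the limit.

Finally, if the tower is eventually pulled back from a curve $C$ of genus at least $2$, then $b_1(X_m)\geq2g(C_m)$ grows linearly in $d_m$.
\end{proof}

\begin{coro}
If $X$ is a surface, then $b_i(X_m)/d_m$ converges to a rational number for every $i$ and every tower.
\end{coro}

\begin{proof}
Use \ref{gromov}, Poincar\'e duality and the equality $\chi(X_m)=d_m\chi(X)$.
\end{proof}

\begin{coro}
Suppose that $\pi_1(X)$ has a profinite presentation with $g$ generators and at most $g-2$ relations. Then some finite \'etale cover of $X$ has a morphism to a smooth projective curve of genus at least $2$ which induces an isomorphism of fundamental groups.
\end{coro}

\begin{proof}
By the Reidemeister--Schreier formula, a connected \'etale cover of degree $d$ has $b_1\geq d+1$. In particular $\pi_1(X)$ is infinite. Apply \ref{gromov} to a cofinal tower. The map $\pi_1(X_{m_0})\to\pi_1(C)$ is onto because $f_*\O=\O$. It is injective because a cofinal system of covers comes from $C$.
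\end{proof}

\begin{coro}\label{euler}
\begin{enumerate}
\item If $\delta=0$, then $b_n(X_m)/d_m\to(-1)^n\chi(X)$. In particular $(-1)^n\chi(X)\geq0$.
\item Suppose that $\gamma=n$ and that, for infinitely many $m$, the $W(k)$-module $H^*(X_m,W\O)$ is finitely generated. Then $\chi(X,\omega_X)\geq0$.
\end{enumerate}
\end{coro}

\begin{proof}
The first assertion follows from \ref{main}.1. For the second, let $v_i$ be the length of the cokernel minus the length of the kernel of the Verschiebung on $H^i(X_m,W\O)$. Then $d_m\chi(X,\O)=\sum(-1)^iv_i$. By finite generation, $v_i$ is the sum of the numbers $1-\lambda$ over the slopes $\lambda$ of $H^i(X_m,W\O)_\Q$. So $v_n\geq0$, while $v_i=o(d_m)$ for $i<n$ by \ref{main}.2.
\end{proof}

For weakly ordinary varieties of maximal Albanese dimension, the inequality $\chi(X,\omega_X)\geq0$ is due to Baudin \cite{Baudin}.

\begin{coro}
Suppose that the tower is defined over $\F_q$, that $\delta=0$ and that $n$ is odd. Then the limits $N_j=\lim_m\#X_m(\F_{q^j})/d_m$ exist and
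$$\sum_{j\geq1}N_jq^{-jn/2}\leq\tfrac12|\chi(X)|.$$
In particular $N_1\leq\frac12|\chi(X)|(q^{n/2}-1)$.
\end{coro}

\begin{proof}
We follow the argument of \cite{DV} for curves. The limits exist because the sequences do not increase. Let $\alpha q^{n/2}$ run through the Frobenius eigenvalues on $H^n(X_m)$. By the trace formula and \ref{main}.1, $d_m^{-1}\sum_\alpha\alpha^j$ tends to $-N_jq^{-jn/2}$. Since $|\alpha|=1$, we have $1+2\sum_{0<j<J}(1-j/J)\,\mathrm{Re}\,\alpha^j\geq0$. We sum over $\alpha$, divide by $d_m$ and use \ref{euler}.1, letting $m$ and then $J$ tend to infinity. The last assertion follows from $N_j\geq N_1$.
\end{proof}

\begin{rem}
The same proof works over $\C$, with the following changes. Lemma \ref{pure} holds for Hodge-theoretic weights. Theorem \ref{index} is replaced by the Hodge--Riemann relations for real classes of type $(r,r)$ in intersection cohomology \cite{dCM}. In \ref{fixed}.2 one takes for $A$ the real part of $H^{r,0}\oplus H^{0,r}$, and in \ref{L} one uses Kodaira vanishing. Theorem \ref{main} then holds with $H^i(X_m,\O)$ in place of $H^i(X_m,W\O)_\Q$. This gives Koll\'ar's inequality when the \emph{algebraic} fundamental group is generically large.
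\end{rem}

\end{document}
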